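\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Conservative endomorphisms]{$C^1$-open and dense continuity of Lyapunov exponents and stable mixing for conservative endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider non-invertible volume-preserving local diffeomorphisms of a closed manifold of any dimension. We prove that a $C^1$-open and dense set of them have simple Lyapunov spectrum almost everywhere and are continuity points for the integrated exponents. For surfaces, this answers a question of Andersson, Carrasco and Saghin. Every $C^2$ map in this set is exponentially mixing. In particular, stable ergodicity is $C^1$-dense among non-invertible conservative $C^2$ maps, with no assumption of domination or partial hyperbolicity.
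\end{abstract}

\maketitle

\section{Introduction}

The ergodic properties of a conservative diffeomorphism are fragile in the $C^1$ topology. By the theorem of Ma\~n\'e and Bochi \cite{B}, a small perturbation makes the Lyapunov exponents of an area-preserving diffeomorphism vanish, unless it is Anosov. In higher dimension, Bochi and Viana \cite{BV} showed that only a dominated splitting protects the gaps in the spectrum. Stable ergodicity also requires domination (Arbieto and Matheus \cite{AM}), although it is $C^1$-dense among partially hyperbolic systems (Avila, Crovisier and Wilkinson \cite{ACW}).

Liang, Marin and Yang \cite{LMY} recovered $C^1$-stability of the center exponents for certain partially hyperbolic diffeomorphisms with bounded $C^2$ norm. Their argument concerns a class of invariant measures of the projective cocycle, the $u$-states. These measures are characterized by an equality of entropies (Tahzibi and Yang \cite{TY}). As a consequence they pass to the limit when the map, the cocycle and the measure all vary.

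A second source of stability is non-invertibility. Viana and Yang \cite{VY} found $C^0$-open sets of non-hyperbolic cocycles over expanding maps on which the exponents are continuous. Andersson, Carrasco and Saghin \cite{ACS} constructed $C^1$-open sets of area-preserving endomorphisms of $\mathbb{T}^2$ with no dominated splitting and with non-zero, continuously varying exponents. Many of their examples are stably ergodic. They asked whether the integrated exponents are continuous, at least on an open and dense set, among all $C^1$ area-preserving endomorphisms of surfaces \cite[Question 4]{ACS}.

We answer the open and dense version of this question affirmatively, and in every dimension. Let $\cE^r(M)$ be the space of non-invertible volume-preserving $C^r$ local diffeomorphisms of a closed connected manifold $M$. (Precise definitions are given in the next section.)

\begin{teoA}
There is a $C^1$-open and dense set $\cU\subset\cE^1(M)$ on which the Lyapunov spectrum is simple almost everywhere and the integrated exponents are continuous.
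\end{teoA}

Continuity cannot be expected everywhere. For instance, on $S^1\times S^2$ take the product of the doubling map with Katok's non-uniformly hyperbolic diffeomorphism \cite{K}, and apply \cite{B} to the second factor.

The same open set governs the statistical behavior of smooth maps.

\begin{teoB}
Every $C^2$ map in $\cU$ is exponentially mixing. Stably ergodic maps contain a $C^1$-open and dense subset of $\cE^r(M)$, for every $2\le r\le\infty$.
\end{teoB}

In \cite[Question 5]{ACS} it is also asked how the exponents depend on the invariant measure near the volume. As in \cite{LMY}, entropy provides a sufficient condition for continuity.

\begin{teoC}
For maps in $\cU$, the Lyapunov exponents of a sequence of ergodic measures converge to those of the volume whenever the measures and their folding entropies converge.
\end{teoC}

The set $\cU$ is defined by asking that all $u$-states on the flag bundle list the exponents in strictly decreasing order. Openness and continuity follow the scheme of \cite{LMY}, see also \cite{VY,ACS}. No $C^2$ bound is needed, since the role of the unstable leaves is played by the sets of preimages of a point, along which the holonomy is trivial.

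The main new result is the \emph{density} of $\cU$. Conditions of expansion on average of this kind have been studied for endomorphisms in \cite{ACS,T}, for random diffeomorphisms in \cite{DD}, and for partially hyperbolic diffeomorphisms in \cite{COSY,Co}. For conservative endomorphisms they were, to our knowledge, available only on particular open sets. We obtain them near an arbitrary map, by a random perturbation and the Lov\'asz local lemma.

Three questions are left open: the density of $\cU$ in the $C^r$ topology for $r>1$, the ergodicity of generic maps that are only $C^1$, and the removal of a zero exponent. By Theorem A, at most one exponent can vanish at a typical point of a map in $\cU$.

\section{Preliminaries and Statements}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, whose volume $m$ has total mass one. For $1\le r\le\infty$, let $\cE^r(M)$ be the set of non-injective $C^r$ local diffeomorphisms $f\colon M\to M$ with $f_*m=m$. We always endow it with the $C^1$ topology. It is non-empty, for example, on tori and on every product $S^1\times M'$.

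Each $f\in\cE^1(M)$ is a covering of some degree $D\ge2$. If $p_f=|\det Df|^{-1}$, the invariance of $m$ reads
\begin{equation}\label{jac}
\sum_{f(y)=x}p_f(y)=1\quad\text{for every }x\in M .
\end{equation}
In particular, $\rho:=\max p_f<1$.

We denote the Lyapunov exponents, counted with multiplicity, by $\lambda_1(f,x)\ge\dots\ge\lambda_n(f,x)$. For an ergodic measure $\nu$ we write $\lambda_i(f,\nu)$. The \emph{integrated exponents} are $\Lambda_i(f)=\int\lambda_i(f,x)\,dm$.

Let $T$ be a finite covering of a compact space onto itself, and $\nu$ an invariant probability. Denote by $q_\nu(y)$ the conditional probability of $y$ given $T(y)$. The \emph{folding entropy} \cite{R} is
$$H(T,\nu)=-\int\log q_\nu\,d\nu .$$
For $f\in\cE^1(M)$ we have $q_m=p_f$.

Let $A$ be an isomorphism between $n$-dimensional Euclidean spaces, and $F=(F_0\subset\dots\subset F_n)$ a complete flag in its domain. Let $\sigma_i(A,F)$ be the logarithm of the norm of the induced map $F_i/F_{i-1}\to AF_i/AF_{i-1}$. For $1\le i<n$, put $\Delta_i=\sigma_i-\sigma_{i+1}$. These quantities are additive:
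$$\sigma_i(A'A,F)=\sigma_i(A',AF)+\sigma_i(A,F).$$

Let $\pi\colon\F\to M$ be the bundle of complete flags of $T^*M$. For $y\in M$ and a flag $F$ at $f(y)$, consider the point $w=(y,Df(y)^*F)$ of $\F$ and set
$$\hat f(w)=(f(y),F),\qquad \sigma_i^f(w)=\sigma_i(Df(y)^*,F),\qquad \Delta_i^f=\sigma_i^f-\sigma_{i+1}^f .$$
Then $\hat f\colon\F\to\F$ is a covering of degree $D$. By (\ref{jac}),
$$Q_f\psi(z)=\sum_{\hat f(w)=z}p_f(\pi w)\,\psi(w)$$
is a Markov operator on $C^0(\F)$. The functions $\sigma^f_i$ and $Q_f\psi$ vary continuously with $f\in\cE^1(M)$, in the uniform norm.

\begin{defn}
A \emph{$u$-state} of $f$ is a probability $\mu$ on $\F$ with $Q_f^*\mu=\mu$. We define $\cU$ as the set of $f\in\cE^1(M)$ such that
$$\int\Delta_i^f\,d\mu>0\quad\text{for every $u$-state $\mu$ and every }1\le i<n .$$
\end{defn}

The name refers to the inverse of the natural extension of $f$, whose local unstable sets consist of all the pasts of a point. We do not require $u$-states to project to $m$. They form a compact set. They are $\hat f$-invariant, because $Q_f(\psi\circ\hat f)=\psi$.

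We can now state the results precisely.

\begin{teoA}
The set $\cU$ is open in $\cE^1(M)$, and $\cU\cap\cE^r(M)$ is $C^1$-dense in $\cE^r(M)$ for every $1\le r\le\infty$. The functions $\Lambda_1,\dots,\Lambda_n$ are continuous on $\cU$. Moreover, for each $f\in\cU$ there is $c>0$ such that every $g$ near $f$ satisfies
$$\lambda_i(g,x)-\lambda_{i+1}(g,x)\ge c\quad\text{for $m$-almost every $x$ and every }1\le i<n.$$
\end{teoA}

\begin{teoB}
Let $f\in\cU\cap\cE^2(M)$. For every small $s>0$ there are $C,c>0$ such that, for all $\varphi\in H^s(M)$, $\psi\in L^2(m)$ and $k\ge0$,
$$\Big|\int\varphi\cdot\psi\circ f^k\,dm-\int\varphi\,dm\int\psi\,dm\Big|\le Ce^{-ck}\|\varphi\|_{H^s}\|\psi\|_{L^2}.$$
\end{teoB}

Here $H^s$ is the Sobolev space, which contains the $\alpha$-H\"older functions if $s<\alpha$. Together, Theorems A and B show that every map in $\cU\cap\cE^2(M)$ is \emph{stably ergodic}: all the $C^1$-nearby maps in $\cE^2(M)$ are ergodic.

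\begin{teoC}
Let $f\in\cU$ and $f_k\to f$ in $\cE^1(M)$. Let $\nu_k$ be ergodic for $f_k$, with $\nu_k\to m$ in the weak$^*$ topology and $H(f_k,\nu_k)\to H(f,m)$. Then $\nu_k$ has simple spectrum for large $k$, and $\lambda_i(f_k,\nu_k)\to\Lambda_i(f)$ for every $i$.
\end{teoC}

\subsection*{Strategy of the proofs}

In Section 3 we characterize $u$-states by their entropy and show that they pass to the limit. This gives Theorem C and all of Theorem A except for the density.

In Section 4 we show that a small independent noise opens all the gaps of an arbitrary sequence of matrices. In Section 5 we make a single map imitate this noise. We compose $f$ with a random conservative diffeomorphism that oscillates at a very small scale. Its derivatives at the different preimages of a point are independent, and there are exponentially many preimages. Thus the average over preimages is close to its expectation, except with doubly exponentially small probability. The local lemma then gives one perturbation that works at all points simultaneously. This is where non-invertibility is essential.

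In Section 6 we prove that the transfer operator is quasi-compact and that its only peripheral eigenfunctions are the constants. The proofs of the theorems are assembled in Section 7.

\section{Limit of $u$-states}

For an $\hat f$-invariant probability $\mu$, define
$$e_f(\mu)=-\int\log p_f\circ\pi\,d\mu-H(\hat f,\mu).$$
For an $f$-invariant probability $\nu$, define $e_f(\nu)=-\int\log p_f\,d\nu-H(f,\nu)$. Notice that $e_f(m)=0$. The next lemma is the counterpart of the criterion of \cite{TY}.

\begin{lemma}\label{crit}
We have $e_f(\mu)\ge0$, with equality if and only if $\mu$ is a $u$-state. Moreover, for every $\psi\in C^0(\F)$,
\begin{equation}\label{pinsker}
\Big|\int(\psi-Q_f\psi)\,d\mu\Big|\le\|\psi\|_\infty\sqrt{2e_f(\mu)} .
\end{equation}
\end{lemma}

\begin{proof}
On each fiber $\hat f^{-1}(z)$, both $q_\mu$ and $p_f\circ\pi$ are probability vectors. The number $e_f(\mu)$ is the integral of their relative entropy with respect to $d\mu(z)$, so it is non-negative. Since $\int\psi\,d\mu=\int\sum_{\hat f(w)=z}q_\mu(w)\psi(w)\,d\mu(z)$, Pinsker's and Jensen's inequalities give (\ref{pinsker}). In particular, $e_f(\mu)=0$ implies that $\mu$ is a $u$-state.

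Conversely, if $\mu$ is a $u$-state, then $\int\psi\cdot\varphi\circ\hat f\,d\mu=\int Q_f\psi\cdot\varphi\,d\mu$ for all continuous $\varphi$ and $\psi$. This means that $q_\mu=p_f\circ\pi$.
\end{proof}

\begin{lemma}\label{lift}
\begin{enumerate}
\item Almost every ergodic component of a $u$-state is a $u$-state.
\item There is a $u$-state that projects to $m$. Every ergodic $f$-invariant probability $\nu$ has an ergodic lift $\mu$ with $e_f(\mu)=e_f(\nu)$.
\item If $\mu$ is ergodic for $\hat f$ and $\int\Delta_i^f\,d\mu>0$ for all $i$, then $\lambda_i(f,\pi_*\mu)=\int\sigma_i^f\,d\mu$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Invariant sets are unions of fibers of $\hat f$. Hence $q_{\mu'}=q_\mu$ for almost every ergodic component $\mu'$ of an invariant measure $\mu$. This gives (1).

Given an $f$-invariant $\nu$, define an operator $Q$ as we defined $Q_f$, with $q_\nu$ in place of $p_f$. Its adjoint preserves the compact convex set of probabilities on $\F$ that project to $\nu$. It is continuous on this set by Lusin's theorem, because for continuous $\psi$ the function $Q\psi$ is bounded, measurable, and continuous along the fibers of $\pi$. A fixed point $\mu$ is $\hat f$-invariant and satisfies $q_\mu=q_\nu\circ\pi$, so $e_f(\mu)=e_f(\nu)$. Taking $\nu=m$, or passing to an ergodic component, we get (2).

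The cocycle $(Df^*)^{-1}$ over $\hat f$ preserves the tautological flag, and the logarithms of its diagonal entries are $-\sigma_i^f$. The exponents of a triangular cocycle are the averages of these logarithms (see \cite[Section 2.2]{GS}). So the numbers $\int\sigma_i^f\,d\mu$ are the exponents of $\pi_*\mu$ in some order, and the hypothesis of (3) determines the order.
\end{proof}

The following is the analogue of \cite[Proposition 5.1]{LMY}.

\begin{prop}\label{limit}
Let $f_k\to f$ in $\cE^1(M)$. Let $\mu_k$ be $\hat f_k$-invariant probabilities with $e_{f_k}(\mu_k)\to0$ and $\mu_k\to\mu$. Then $\mu$ is a $u$-state of $f$, and $\int\sigma_i^{f_k}\,d\mu_k\to\int\sigma_i^f\,d\mu$.
\end{prop}

\begin{proof}
Pass to the limit in (\ref{pinsker}), using that $Q_{f_k}\psi\to Q_f\psi$ and $\sigma_i^{f_k}\to\sigma_i^f$ uniformly.
\end{proof}

\begin{cor}\label{open}
For every $f\in\cU$ there are $c>0$ and a neighborhood $\mathcal V$ of $f$ such that $\int\Delta_i^g\,d\mu\ge c$ for all $i$, all $g\in\mathcal V$ and all $\hat g$-invariant $\mu$ with $e_g(\mu)\le c$. In particular, $\cU$ is open.
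\end{cor}

\begin{proof}
Otherwise, Proposition \ref{limit} produces a $u$-state of $f$ with $\int\Delta_i^f\,d\mu\le0$ for some $i$.
\end{proof}

\begin{cor}\label{formula}
If $f\in\cU$ and $\mu$ is a $u$-state, then $\int\sigma_i^f\,d\mu=\int\lambda_i(f,x)\,d\pi_*\mu(x)$.
\end{cor}

\begin{proof}
Apply items (1) and (3) of Lemma \ref{lift} to the ergodic decomposition of $\mu$.
\end{proof}

\section{Products of matrices with noise}

That noise creates gaps in non-stationary products is known, see \cite{GK,BDQ}. We need a version that is uniform in the initial flag and allows the noise to have a singular part. We prove it by a fiberwise form of the $L^2$ argument of Virtser \cite{Vi}.

\begin{prop}\label{gap}
Let $\vartheta$ be a compactly supported probability on $SL(n,\R)$ which, on a neighborhood of the identity, dominates a positive multiple of Haar measure. Let $\xi_1,\xi_2,\dots$ be independent with law $\vartheta$. Given $L>1$, there is $\ell\ge1$ such that
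$$\E\,\Delta_i(\xi_\ell B_\ell\cdots\xi_1B_1,F)\ge3$$
for all $1\le i<n$, all flags $F$ of $\R^n$, and all matrices $B_j$ with $\|B_j^{\pm1}\|\le L$.
\end{prop}

\begin{proof}
Fix $i$. Call \emph{circle} a set of flags obtained by letting $F_i$ vary and fixing the other subspaces. It is the projective line of $F_{i+1}/F_{i-1}$, and we give it the normalized angular measure. A matrix $A$ maps circles to circles, with derivative $e^{-\Delta_i(A,F)}$ at $F$.

For a continuous function $\psi$ on flags, let $\|\psi\|$ be the supremum of its $L^2$ norms over all circles. The operators
$$U_A\psi(F)=e^{-\Delta_i(A,F)/2}\,\psi(AF)$$
are isometries for this norm, and $U_{A'A}=U_AU_{A'}$. Put $U=\int U_\xi\,d\vartheta(\xi)$.

\smallskip
\emph{Step 1: a decomposition of $\vartheta$.}
Let $\vartheta'$ and $\kappa$ be the normalized Haar measures of small neighborhoods of the identity in $SL(n,\R)$ and $SL(2,\R)$, respectively. We take the latter invariant under conjugation by $O(2)$. Given a circle $\mathcal C$, let $SL(2,\R)$ act on the plane $F_{i+1}\cap F_{i-1}^\perp$, and trivially on its orthogonal complement. This action preserves $\mathcal C$.

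Let $\vartheta_1$ be the law of $\xi'S$, where $\xi'$ and $S$ are independent with laws $\vartheta'$ and $\kappa$. It has bounded density and is supported near the identity. Hence there is $a\in(0,1)$, independent of $\mathcal C$, such that
\begin{equation}\label{dec}
\vartheta=a\vartheta_1+(1-a)\vartheta_2
\end{equation}
for some probability $\vartheta_2$.

\smallskip
\emph{Step 2: $U$ is a strict contraction.}
We claim that $V=\int U_S\,d\kappa(S)$ has norm $\theta_0<1$ on $L^2(\mathcal C)$. If not, there are unit vectors $\psi_k$ with
$$\iint\|U_S\psi_k-U_{S'}\psi_k\|^2_{L^2(\mathcal C)}\,d\kappa\,d\kappa=2-2\|V\psi_k\|^2_{L^2(\mathcal C)}\to0 .$$
Let $\tau$ be an accumulation point of the probabilities with densities $|\psi_k|^2$. Then $S^{-1}_*\tau$ is the same for almost every $S$, hence for every $S$ near the identity. So $\tau$ is an $SL(2,\R)$-invariant probability on the projective line, which is impossible.

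The restriction of $\int U_\xi\psi\,d\vartheta_1$ to $\mathcal C$ is obtained by applying $V$ to the restriction of $\int U_{\xi'}\psi\,d\vartheta'$. By (\ref{dec}),
$$\|U\|\le\theta:=1-a(1-\theta_0)<1 .$$

\smallskip
\emph{Step 3: conclusion.}
Let $b_\ell$ be the infimum, over $F$ and the $B_j$, of the expectation in the statement. Let $\mathcal C$ be the circle through $B_1F$, and decompose the law of $\xi_1$ as in (\ref{dec}). Below, $C$ does not depend on $\ell$, $F$ or the $B_j$.

If $\xi_1$ has law $\vartheta_2$, the expectation is at least $b_{\ell-1}-C$. If $\xi_1=\xi'S$, the flag $SB_1F$ has a density on $\mathcal C$ bounded by $C$. It is independent of $A=\xi_\ell B_\ell\cdots\xi_2B_2\xi'$. The function $F'\mapsto\E\,e^{-\Delta_i(A,F')/2}$ is obtained from the constant $1$ by applying isometries, an average of isometries, and $\ell-1$ copies of $U$. Therefore
$$\E\,e^{-\Delta_i(A,SB_1F)/2}\le C\theta^{\ell-1}.$$
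By Jensen's inequality, the expectation in this case is at least $2(\ell-1)|\log\theta|-C$. We conclude that
$$b_\ell\ge(1-a)b_{\ell-1}+2a(\ell-1)|\log\theta|-C,\qquad b_0=0,$$
and so $b_\ell\to\infty$.
\end{proof}

\section{Construction of the perturbation}

This section is devoted to the following result.

\begin{prop}\label{dense}
For every $f\in\cE^1(M)$ there are $C^\infty$ volume-preserving diffeomorphisms $h$, arbitrarily $C^1$-close to the identity, such that $f\circ h^{-1}\in\cU$.
\end{prop}

The parameters are chosen in this order: a small amplitude $\varepsilon$, a length $\ell$, a large depth $t$, and a small scale $\delta$. The constants $C,C_1,C_2,\dots$ may depend on $M$, $f$ and $\varepsilon$, but never on $t$ or $\delta$.

\subsection{A random diffeomorphism}

We use rescaled local perturbations, as in \cite{B,BB}, and place them at random.

Fix a smooth function $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. For a traceless endomorphism $a$ of an $n$-dimensional Euclidean space, consider the vector field whose orthonormal coordinates are
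$$X_a(u)_i=\frac1n\sum_j\partial_j\Big(\chi(|u|)\big((au)_iu_j-(au)_ju_i\big)\Big).$$
It does not depend on the orthonormal basis. It is divergence free by antisymmetry, and it equals $au$ for $|u|<1/2$. Let $H_a$ be its time-one map. If $\varepsilon$ is small and the Hilbert--Schmidt norm satisfies $|a|\le\varepsilon$, then $H_a$ is $O(\varepsilon)$-close to the identity in the $C^2$ topology, and $H_a(u)=e^au$ for $|u|\le1/4$.

Fix a finite atlas of volume-preserving charts. For $z\in M$, select measurably a chart $\Psi$ whose domain contains a ball of uniform radius about $z$, and put
$$\phi_z(v)=\Psi^{-1}\big(\Psi(z)+D\Psi(z)v\big),\qquad v\in T_zM\text{ small}.$$
These maps preserve volume, have uniform $C^2$ bounds, and satisfy $D\phi_z(0)=\mathrm{Id}$. For a traceless endomorphism $a$ of $T_zM$, let $h_{z,a}$ be the conjugate of $H_a$ by $v\mapsto\phi_z(\delta v)$, extended by the identity. It is supported in $B(z,2\delta)$.

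Take a Poisson process on $M$ with intensity $\delta^{-n}m$. Mark each of its points $z$ with an independent $a$, uniformly distributed in the ball $\{|a|\le\varepsilon\}$ of traceless endomorphisms. Keep the points that have no other point of the process within distance $4\delta$. Let $h$ be the composition of the maps $h_{z,a}$ over the kept points; their supports are disjoint. For small $\delta$:

\begin{itemize}
\item[(H1)] $h$ is a $C^\infty$ volume-preserving diffeomorphism, $O(\varepsilon)$-close to the identity in the $C^1$ topology. It moves points by at most $4\delta$. The derivatives of $h^{\pm1}$ are $C/\delta$-Lipschitz.
\item[(H2)] The germ of $h$ at $y$ is determined by the marked process in $B(y,6\delta)$.
\end{itemize}

\begin{lemma}\label{law}
There is a probability $\vartheta$ as in Proposition \ref{gap} with the following property. If $\delta\to0$ and $y_\delta\to y$, then the law of $(Dh(y_\delta)^{-1})^*$, read in a continuous orthonormal frame near $y$, converges weakly to $\vartheta$.
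\end{lemma}

\begin{proof}
Let $\psi$ be a continuous function of matrices that vanishes at the identity. At most one kept point affects $y_\delta$. So Mecke's formula \cite[Theorem 4.1]{LP} gives
$$\E\,\psi(Dh(y_\delta))=\int e^{-\delta^{-n}m(B(z,4\delta))}\,\E_a\,\psi(Dh_{z,a}(y_\delta))\,\delta^{-n}dm(z).$$
Only points $z\in B(y_\delta,2\delta)$ contribute. For these, $\phi_z^{-1}(y_\delta)=\exp_z^{-1}(y_\delta)+O(\delta^2)$. Rescaling by $\delta$, we see that the integral converges to
$$e^{-4^nv_n}\int_{|u|<1}\E_a\,\psi(DH_a(u))\,du,$$
where $v_n$ is the volume of the unit ball of $\R^n$. The region $|u|\le1/4$ contributes a multiple of the law of $e^a$, which has a positive continuous density near the identity. The map $A\mapsto(A^{-1})^*$ preserves this property.
\end{proof}

\subsection{Trees of preimages}

Put $g=f\circ h^{-1}$. The $g$-preimages of $x$ are the points $h(y)$ with $f(y)=x$, and
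\begin{equation}\label{chain}
p_g(h(y))=p_f(y),\qquad Dg(h(y))^*=(Dh(y)^{-1})^*\,Df(y)^* .
\end{equation}
Thus $g\in\cE^1(M)$ and $p_g\le\rho$. Fix $L\ge2$ and $K\ge1$ such that, for every realization, $\|Df^{\pm1}\|\le L$, $\|Dg^{\pm1}\|\le L$ and $|\Delta_i^g|\le K$. Let $\ell$ be given by Proposition \ref{gap} for $\vartheta$ and $L$. Set $N=t+\ell$ and
$$Z_i=\sum_{j=1}^{\ell}Q_g^j\Delta_i^g,\qquad G_i=Q_g^tZ_i .$$
Both functions are bounded by $K\ell$. By additivity,
\begin{equation}\label{Z}
Z_i(x,F)=\sum_{g^\ell(y)=x}p_{g^\ell}(y)\,\Delta_i(Dg^\ell(y)^*,F).
\end{equation}
Moreover, for every $u$-state $\mu$ of $g$,
\begin{equation}\label{intG}
\int G_i\,d\mu=\ell\int\Delta_i^g\,d\mu .
\end{equation}

Let $T(x)$ be the disjoint union of the sets $f^{-j}(x)$, $1\le j\le N$. If $\delta$ is small, every $y\in f^{-j}(x)$ has a \emph{continuation} $y'\in g^{-j}(x)$. It is defined recursively, starting from $x'=x$: we put $y'=h(\tilde y)$, where $\tilde y$ is the $f$-preimage near $y$ of the continuation of $f(y)$. This is a bijection between $f^{-j}(x)$ and $g^{-j}(x)$. By (H1), both $\tilde y$ and $y'$ are within $4L^N\delta$ of $y$.

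Let $R=10L^N$, and let $\omega_y$ be the restriction of the marked process to $B(y,R\delta)$. By (H2), $y'$ and $Dg(y')$ are determined by $\omega_y,\omega_{f(y)},\dots,\omega_{f^{j-1}(y)}$.

We must treat periodic points separately. Let $P$ be the compact set of points of period at most $N$ for $f$. The map $f^t$ is injective on $P$ and locally injective, so it is injective on a neighborhood $W'$ of $P$. Fix an open set $W\supset P$ whose closure lies in the interior of $W'$. For small $\delta$, every point has at most one $g^t$-preimage in $W$. Hence $Q_g^t1_{\pi^{-1}W}\le\rho^t$, and
\begin{equation}\label{per}
\mu(\pi^{-1}W)\le\rho^t\quad\text{for every $u$-state $\mu$ of $g$.}
\end{equation}

Put $X=M\setminus W$. If $x\in X$, the points of $T(x)$ are pairwise distinct, since otherwise $x\in P$. By compactness, they are separated uniformly in $x\in X$. Consequently, for small $\delta$ and every $x\in X$, \emph{the variables $\omega_y$, $y\in T(x)$, are independent}.

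\subsection{The estimate at one point}

\begin{lemma}\label{one}
Given $t$, if $\delta$ is small enough, then for all $x\in X$, all flags $F$ at $x$ and all $i$,
$$\mathbb P\big(G_i(x,F)<1\big)\le\exp\Big(-\frac{\rho^{-t}}{2K^2\ell^2}\Big).$$
\end{lemma}

\begin{proof}
Condition on the variables $\omega_y$ with $y\in f^{-j}(x)$, $1\le j\le t$. For each $u\in f^{-t}(x)$, this fixes the continuation $u'$, the flag $F_u=Dg^t(u')^*F$ and the weight $P_u=p_{g^t}(u')$. We have
$$G_i(x,F)=\sum_uP_u\,Z_i(u',F_u),\qquad\sum_uP_u=1,\qquad\sum_uP_u^2\le\rho^t .$$
The variable $Z_i(u',F_u)$ now depends only on the $\omega_y$ with $y\in f^{-1}(u)\cup\dots\cup f^{-\ell}(u)$. So these variables are conditionally independent as $u$ varies.

We claim that their conditional expectations are at least $2$ when $\delta$ is small, uniformly in all the data. Otherwise, take a sequence of counterexamples with $\delta\to0$, along which $i$ is constant and $x$, $u$ and $F_u$ converge.

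Consider one term of (\ref{Z}). It corresponds to a sequence $y_1,\dots,y_\ell$ with $f(y_1)=u$ and $f(y_{j+1})=y_j$, which we may assume to converge as well. Use orthonormal frames near the limit points. The weight of this term converges to a deterministic number, and the matrices $Df(\tilde y_j)^*$ converge to deterministic matrices $B_j$ with $\|B_j^{\pm1}\|\le L$. Both convergences are uniform over the realizations.

The point $\tilde y_j$ is determined by the conditioning and by $\omega_{y_1},\dots,\omega_{y_{j-1}}$. Given these, $Dh(\tilde y_j)$ is the derivative at a fixed point, computed from the independent variable $\omega_{y_j}$. By Lemma \ref{law}, the conditional law of $(Dh(\tilde y_j)^{-1})^*$ tends to $\vartheta$, uniformly in the earlier variables. So the joint law of these $\ell$ matrices tends to $\vartheta^{\ell}$. By (\ref{chain}) and Proposition \ref{gap}, the conditional expectation of $Z_i(u',F_u)$ tends to a convex combination of numbers that are at least $3$. This proves the claim.

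Hoeffding's inequality now bounds the conditional probability of $\{G_i(x,F)<1\}$ by $\exp\big(-2/\sum_u(2K\ell P_u)^2\big)$, which gives the lemma.
\end{proof}

\subsection{Passing to all points}

We compare flags and derivatives at nearby points by parallel transport.

\begin{lemma}\label{lip}
There is $C_1>1$ with the following property. Given $t$, let $\eta=C_1^{-N}/4$. If $\delta$ is small enough, then for every realization
$$|G_i(x_1,F^1)-G_i(x_2,F^2)|\le1/2$$
whenever $\dist(x_1,x_2)\le\eta\delta$ and $\dist(F^1,F^2)\le\eta$.
\end{lemma}

\begin{proof}
Corresponding $g$-preimages of $x_1$ and $x_2$, of depth at most $N$, are within $L^N\eta\delta$ of each other. By (H1) and the uniform continuity of $Df$, the derivatives of $g$ at these points differ by at most $CL^N\eta+o(1)$ as $\delta\to0$.

The function $G_i$ is a sum of at most $ND^N$ terms. Each term is a product of at most $N$ weights and of one value of $\Delta_i$, at a flag obtained by applying at most $N$ matrices. Each of these operations is uniformly Lipschitz on the set of matrices with $\|A^{\pm1}\|\le L$. So the difference is at most $C_1^N\eta+o(1)$, for a suitable $C_1$.
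\end{proof}

We use the Lov\'asz local lemma in its symmetric form \cite[Corollary 5.1.2]{AS}. Consider finitely many events, each of probability at most $\alpha$. Suppose that each is independent of the $\sigma$-algebra generated by all the others except at most $\beta$ of them. If $e\alpha(\beta+1)\le1$, then with positive probability none of the events occurs.

\begin{proof}[Proof of Proposition \ref{dense}]
Let $\mathcal N$ be a maximal $\eta\delta$-separated subset of $X$. For each $x\in\mathcal N$, choose an $\eta$-dense set of at most $C\eta^{-n^2}$ flags at $x$. Let $E_x$ be the event that $G_i(x,F)<1$ for some $i$ and some chosen flag $F$. By Lemma \ref{one},
$$\mathbb P(E_x)\le C_2^N\exp\Big(-\frac{\rho^{-t}}{2K^2\ell^2}\Big).$$

The event $E_x$ is determined by the marked process in $\Omega_x=\bigcup_{y\in T(x)}B(y,R\delta)$. Suppose that $\Omega_{\bar x}$ meets $\Omega_x$. Then $\bar x$ is within $2RL^N\delta$ of a point $f^j(y)$, with $y\in T(x)$ and $1\le j\le N$. There are at most $ND^{N+1}$ such points, and each of these balls contains at most $C(RL^N/\eta)^n$ points of $\mathcal N$. Hence $E_x$ is independent of the $\sigma$-algebra generated by all the other events except at most $C_3^N$ of them. This bound does not depend on $\delta$.

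Recall that $N=t+\ell$. We can therefore fix $t$ so large that
$$e\,C_2^N(C_3^N+1)\exp\Big(-\frac{\rho^{-t}}{2K^2\ell^2}\Big)\le1
\qquad\text{and}\qquad\frac{1-\rho^t}{2}>K\ell\rho^t .$$
Then fix $\delta$ small enough for all the previous statements. The local lemma provides a realization $h$ for which no $E_x$ occurs. By Lemma \ref{lip}, $G_i\ge1/2$ on $\pi^{-1}X$ for every $i$.

Let $\mu$ be a $u$-state of $g=f\circ h^{-1}$. By (\ref{intG}) and (\ref{per}),
$$\ell\int\Delta_i^g\,d\mu\ge\frac{1-\rho^t}{2}-K\ell\rho^t>0 .$$
So $g\in\cU$. Since $\varepsilon$ is arbitrarily small, (H1) finishes the proof.
\end{proof}

\section{The transfer operator}

In this section $f\in\cU\cap\cE^2(M)$. The transfer operator
$$\cL u(x)=\sum_{f(y)=x}p_f(y)u(y)$$
is the adjoint of $u\mapsto u\circ f$ in $L^2(m)$. It has norm one on $L^2$ and is bounded on $H^1$, hence on $H^s$ for $0<s<1$.

Given $N\ge1$, we write $B_y=Df^N(y)$. We denote by $\E_x$ the average over $y\in f^{-N}(x)$ with weights $p_{f^N}(y)$.

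\subsection{Growth of covectors}

\begin{lemma}\label{cov}
\begin{enumerate}
\item For every small $s>0$ and every $\theta>0$, there is $N$ such that $\E_x|B_y^*\xi|^{-2s}\le\theta|\xi|^{-2s}$ for all $x$ and all non-zero $\xi\in T_x^*M$.
\item For every $\gamma>0$ and every large $N$, we have $\E_x\big(|B_y^*\xi|^2/\|B_y\|^2\big)\ge e^{-\gamma N}|\xi|^2$ for all $x$ and all $\xi\in T_x^*M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following fact. If $\psi$ is continuous and $\int\psi\,d\mu<b$ for every $u$-state $\mu$, then $\frac1N\sum_{j=1}^NQ_f^j\psi<b$ everywhere for large $N$. Indeed, every accumulation point of the measures $\frac1N\sum_{j=1}^N(Q_f^*)^j\delta_{z_N}$, with $z_N\in\F$, is a $u$-state.

Let $\xi$ be a unit covector at $x$, and $F$ a flag with $F_1=\R\xi$. Then
$$\sum_{j=1}^NQ_f^j\sigma_1^f(x,F)=\E_x\log|B_y^*\xi| .$$

(1) We have $\sum_i\sigma_i^f=-\log p_f\circ\pi\ge|\log\rho|$. Since $f\in\cU$, every $u$-state satisfies $\int\sigma_1^f\,d\mu\ge|\log\rho|/n$. So there is $N$ with $\E_x\log|B_y^*\xi|\ge1$ for all unit $\xi$. For this $N$ and small $s$,
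$$\E_x|B_y^*\xi|^{-2s}\le1-2s+O(s^2)<1 .$$
The supremum of the left-hand side is submultiplicative in $N$. It suffices to replace $N$ by a large multiple.

(2) Put $\psi_k=\frac1k\log\|Df^k\|\circ\pi-\sigma_1^f$. For each $u$-state $\mu$, the sequence $\int\psi_{2^j}\,d\mu$ decreases to $0$, by subadditivity and Corollary \ref{formula}. By Dini's theorem, there is $k$ such that $\int\psi_k\,d\mu<\gamma/4$ for all $u$-states. Subadditivity also gives
$$\log\|B_y\|\le\sum_{j=0}^{N-1}\frac1k\log\|Df^k(f^jy)\|+C_k .$$
Therefore, for large $N$ and unit $\xi$,
$$\E_x\log\frac{\|B_y\|}{|B_y^*\xi|}\le\sum_{j=1}^NQ_f^j\psi_k(x,F)+C_k\le\frac{\gamma N}2 .$$
Jensen's inequality concludes the proof.
\end{proof}

\subsection{Quasi-compactness}

Item (1) of Lemma \ref{cov} is the condition of virtual expansion of Tsujii \cite{T}. He proved the next result for $C^\infty$ maps; see \cite{DD} for random diffeomorphisms. We include a proof for $C^2$ maps.

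\begin{prop}\label{LY}
For every small $s>0$ there are $N$ and $C_N$ such that
$$\|\cL^Nu\|_{H^s}\le\tfrac12\|u\|_{H^s}+C_N\|u\|_{L^2}\quad\text{for all }u\in H^s .$$
\end{prop}

\begin{proof}
We take $\|u\|_{H^s}^2=\|u\|_{L^2}^2+[u]^2$, where
$$[u]^2=\iint\frac{|u(x)-u(x')|^2}{\dist(x,x')^{n+2s}}\,dm\,dm .$$
On $\R^n$, the same expression is a constant multiple of $\int|\xi|^{2s}|\hat u(\xi)|^2d\xi$. Let $\theta$ be small, and take $N$ from Lemma \ref{cov}(1). Write $a\lesssim b$ if $a\le Cb+C_N\|u\|_{L^2}^2$, where $C$ is independent of $\theta$ and $N$.

For a Lipschitz function $\chi$,
$$(\chi u)(x)-(\chi u)(x')=\chi(x)\big(u(x)-u(x')\big)+u(x')\big(\chi(x)-\chi(x')\big).$$
It follows that, for every finite family of Lipschitz functions with $\sum_j\chi_j^2=1$,
\begin{equation}\label{loc}
\tfrac12[u]^2-C'\|u\|_{L^2}^2\le\sum_j[\chi_ju]^2\le2[u]^2+C'\|u\|_{L^2}^2,
\end{equation}
where $C'$ depends on the family.

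Choose such a family supported in balls, with centers $x_j$, whose radius is very small in terms of $N$. For $y\in f^{-N}(x_j)$, let $\Gamma_y$ be the inverse branch of $f^N$ that sends $x_j$ to $y$. Let $\chi_{j,y}$ be equal to $\chi_j\circ f^N$ on the image of this branch, and to $0$ elsewhere. Then $\sum_{j,y}\chi_{j,y}^2=1$.

Fix $j$ and put $p_y=p_{f^N}(y)$. In normal coordinates at $x_j$,
$$\chi_j\cL^Nu=\sum_yp_yv_y,\qquad\text{where}\quad v_y=\Big(\frac{p_{f^N}}{p_y}\,\chi_{j,y}u\Big)\circ\Gamma_y\circ\exp_{x_j}.$$
By the Cauchy--Schwarz inequality and the choice of $N$,
$$|\xi|^{2s}\Big|\sum_yp_y\hat v_y(\xi)\Big|^2\le\theta\sum_yp_y|B_y^*\xi|^{2s}|\hat v_y(\xi)|^2 .$$
Integrate in $\xi$, change variables, and use $p_y|\det B_y|=1$. We obtain
$$[\chi_j\cL^Nu]^2\lesssim\theta\sum_y[v_y\circ B_y]^2 .$$

The map $\Gamma_y\circ\exp_{x_j}\circ B_y$ has derivative $\mathrm{Id}$ at the origin. So it is $2$-bi-Lipschitz on a ball whose radius depends only on $N$. As the supports of the $\chi_j$ are very small, the support of $v_y\circ B_y$ lies in the concentric ball of half the radius. The function $p_{f^N}/p_y$ is Lipschitz and at most $2$ near $y$. Hence $[v_y\circ B_y]^2\lesssim[\chi_{j,y}u]^2$.

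Summing over $j$ and applying (\ref{loc}) to both families, we get
$$[\cL^Nu]^2\le C\theta[u]^2+C_N\|u\|_{L^2}^2 .$$
It remains to take $C\theta\le1/4$.
\end{proof}

\subsection{Peripheral eigenfunctions}

Quasi-compactness still allows finitely many ergodic components. We exclude them by transporting test vector fields along the directions that the inverse branches contract most.

\begin{prop}\label{const}
Let $0<s<1$. If $u\in H^s$ and $\cL u=\zeta u$ with $|\zeta|=1$, then $u$ is constant.
\end{prop}

\begin{proof}
The map $u\mapsto(\cL u)\circ f$ is an orthogonal projection of $L^2$, and it preserves the norm of our $u$. Hence $u=\zeta\,u\circ f$.

For a $C^1$ vector field $Y$, put $I(Y)=\int u\dv Y\,dm$. The operator $\dv$ is bounded from $H^{1-s}$ to $H^{-s}$. So, by interpolation,
\begin{equation}\label{interp}
|I(Y)|\le C\|u\|_{H^s}\,\|Y\|_{C^0}^{s}\,\|Y\|_{C^1}^{1-s}.
\end{equation}
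We will show that $I=0$.

Fix $0<\gamma<s|\log\rho|/n$. Take $N$ as in Lemma \ref{cov}(2), and so large that
$$b\,\tau^s<1,\qquad\text{where}\quad b=ne^{\gamma N},\quad\tau=\rho^{N/n}.$$
Identify vectors and covectors by the metric, and let $|B|$ be the Hilbert--Schmidt norm. Then $|B_y|\ge|\det B_y|^{1/n}\ge1/\tau$. The field of symmetric endomorphisms
$$\Sigma(x)=\E_x\,\frac{B_yB_y^*}{|B_y|^2}$$
is of class $C^1$. By Lemma \ref{cov}(2), it is invertible and $\|\Sigma^{-1}\|\le b$. Define an operator on $C^1$ vector fields by
$$\cK Y(y)=\frac{B_y^*}{|B_y|^2}\,\Sigma(f^Ny)^{-1}\,Y(f^Ny).$$

By construction, $\E_x\big(B_y\,\cK Y(y)\big)=Y(x)$. Thus, for every smooth function $v$,
$$\int(v\circ f^N)\dv\cK Y\,dm=-\int Dv(f^Ny)\,B_y\,\cK Y(y)\,dm(y)=-\int Dv\,(Y)\,dm=\int v\dv Y\,dm .$$
The equality of the first and last terms extends to all $v\in L^2$. Taking $v=u$, we find $|I(\cK Y)|=|I(Y)|$.

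On the other hand,
$$\|\cK Y\|_{C^0}\le b\tau\|Y\|_{C^0},\qquad\|\nabla\cK Y\|_{C^0}\le b\|\nabla Y\|_{C^0}+C_N\|Y\|_{C^0}.$$
In the second inequality, the factor $\|B_y\|$ produced by differentiating $Y\circ f^N$ is cancelled by $B_y^*/|B_y|^2$. Since $\tau<1$, iteration gives
$$\|\cK^jY\|_{C^0}\le(b\tau)^j\|Y\|_{C^0},\qquad\|\cK^jY\|_{C^1}\le C_N'\,b^j\|Y\|_{C^1}.$$
By (\ref{interp}), $|I(Y)|=|I(\cK^jY)|=O\big((b\tau^s)^j\big)$, which tends to $0$. So the gradient of $u$ vanishes in the sense of distributions. As $M$ is connected, $u$ is constant.
\end{proof}

\section{Proof of the theorems}

\subsection{Theorem A}

The set $\cU$ is open by Corollary \ref{open}. If $f\in\cE^r(M)$, the maps $f\circ h^{-1}$ of Proposition \ref{dense} are in $\cE^r(M)$. This proves the density.

Let $f\in\cU$, and take $c$ and $\mathcal V$ from Corollary \ref{open}. For $g\in\mathcal V$, Lemma \ref{lift}(2) gives a $u$-state that projects to $m$. Almost all its ergodic components are $u$-states. By Corollary \ref{open} and Lemma \ref{lift}(3), consecutive exponents of their projections differ by at least $c$. These projections average to $m$, so the same gap holds at $m$-almost every point.

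Finally, let $f_k\to f$, and let $\mu_k$ be a $u$-state of $f_k$ that projects to $m$. Every subsequence has a further subsequence converging to some $\mu$. By Proposition \ref{limit}, $\mu$ is a $u$-state of $f$, and it projects to $m$. By Corollary \ref{formula}, along this subsequence
$$\Lambda_i(f_k)=\int\sigma_i^{f_k}\,d\mu_k\longrightarrow\int\sigma_i^f\,d\mu=\Lambda_i(f).\eqno\qed$$

\subsection{Theorem B}

The operator $\cL$ is bounded on $H^s$ and has norm one on $L^2$, and the inclusion $H^s\subset L^2$ is compact. By Proposition \ref{LY}, the theorem of Ionescu Tulcea and Marinescu \cite{IM} applies. It gives a decomposition
$$\cL^k=\sum_j\zeta_j^k\,\Pi_j+\mathcal R^k\quad\text{on }H^s,\qquad k\ge1 .$$
Here the sum is finite, the $\zeta_j$ are the eigenvalues of modulus one, the $\Pi_j$ are projections onto their eigenspaces, and $\mathcal R$ has spectral radius less than one.

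By Proposition \ref{const}, the only such eigenvalue is $1$, and its eigenspace consists of the constants. Since $\cL$ preserves integrals, the projection is $\varphi\mapsto\int\varphi\,dm$. The theorem follows from $\int\varphi\cdot\psi\circ f^k\,dm=\int\cL^k\varphi\cdot\psi\,dm$. \qed

\subsection{Theorem C}

The hypotheses give $e_{f_k}(\nu_k)\to e_f(m)=0$. By Lemma \ref{lift}(2), $\nu_k$ has an ergodic lift $\mu_k$ with $e_{f_k}(\mu_k)\to0$. For large $k$, Corollary \ref{open} and Lemma \ref{lift}(3) show that $\nu_k$ has simple spectrum and that
$$\lambda_i(f_k,\nu_k)=\int\sigma_i^{f_k}\,d\mu_k .$$
By Proposition \ref{limit}, every accumulation point $\mu$ of $(\mu_k)$ is a $u$-state of $f$, and it projects to $m$. Along the corresponding subsequence, the integrals above converge to $\int\sigma_i^f\,d\mu$. This equals $\Lambda_i(f)$ by Corollary \ref{formula}. \qed

\end{document}
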